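\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=3cm, bottom=3cm, left=2.3cm, right=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Invariance of white noise for the three-wave and $N$-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
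\maketitle

\begin{abstract}
We construct a global flow for the three-wave resonant interaction equations on the line, in the soliton exchange regime, with white noise initial data, and we prove that it preserves the Rayleigh--Jeans white noises. The same holds for the skew-Hermitian $N$-wave equations. The problem is probabilistically critical: the first nonlinear Picard iterate is as rough as the data. We pass from the noise to its development in the unitary group, show that the projection of the development to the flag manifold is the limit of its classical approximations, and compute its law with a family of exact solutions built from Euler angles.
\end{abstract}

\section{Introduction}

This paper is concerned with the statistical equilibria of the \emph{three-wave equations}
\begin{equation}\label{eq:3wave}
(\partial_t+c_1\partial_x)u_1=-\bar u_2u_3,\qquad
(\partial_t+c_2\partial_x)u_2=-\bar u_1u_3,\qquad
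(\partial_t+c_3\partial_x)u_3=u_1u_2,
\end{equation}
where $u_j\colon\R^2\to\C$ and $c_1<c_3<c_2$. They are the basic model for a resonant triad of waves in a medium with quadratic nonlinearity~\cite{ZM,KRB}. The system is Hamiltonian and conserves $\int(|u_1|^2+|u_3|^2)\dd x$ and $\int(|u_2|^2+|u_3|^2)\dd x$. One therefore expects it to preserve the law of three independent complex white noises $\xi_j$ whose intensities satisfy the Rayleigh--Jeans relation
\begin{equation}\label{eq:RJ}
\frac1{n_3}=\frac1{n_1}+\frac1{n_2}.
\end{equation}
We construct the flow for such data and prove this invariance. There are two obstacles.
\begin{enumerate}
\item White noise just fails to belong to $H^{-1/2}_{\mathrm{loc}}$, whereas the classical Cauchy theory is set in $L^2$.
\item The nonlinearity does not smooth. The first nonlinear Picard iterate for $u_3$ is
\[
v(t,x)=\int_0^t\xi_1(x-c_3(t-s)-c_1s)\,\xi_2(x-c_3(t-s)-c_2s)\,\dd s,
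\]
and a change of variables gives $\E|\langle v(t),\varphi\rangle|^2=n_1n_2t\,\|\varphi\|_{L^2}^2/(c_2-c_1)$. This is again the covariance of a white noise. Interactions between three comparable frequencies are of order one however high the frequencies are, so the problem is critical in the sense of~\cite{DNY}.
\end{enumerate}

It costs nothing to treat the $N$-wave equations. Fix $N\ge3$, real numbers $a_1>\dots>a_N$ and $b_1,\dots,b_N$, and write $a_{ij}=a_i-a_j$, and similarly for other vectors. We assume that the speeds $c_{ij}=b_{ij}/a_{ij}$, $i<j$, are distinct. The unknown $U$ takes values in the space $\fm$ of skew-Hermitian matrices with zero diagonal, and solves
\begin{equation}\label{eq:Nwave}
(\partial_t+c_{ij}\partial_x)U_{ij}=\sum_{k\ne i,j}(c_{kj}-c_{ik})U_{ik}U_{kj}.
\end{equation}
Fix also $\beta_1>\dots>\beta_N$. By \emph{white noise} we mean the $\fm$-valued distribution $\xi$ whose entries $\xi_{ij}$, $i<j$, are independent complex white noises on $\R$ with
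\begin{equation}\label{eq:noise}
\E|\langle\xi_{ij},\varphi\rangle|^2=\frac{a_{ij}}{\beta_{ij}}\|\varphi\|^2_{L^2}.
\end{equation}
To recover~\eqref{eq:3wave}, take $N=3$, $a_{12}=c_2-c_3$, $a_{23}=c_3-c_1$, $c_{12}=c_1$, $c_{23}=c_2$, and
\[
u_1=\sqrt{a_{13}a_{23}}\,U_{12},\qquad u_2=\sqrt{a_{12}a_{13}}\,U_{23},\qquad u_3=\sqrt{a_{12}a_{23}}\,U_{13}.
\]
As $\beta$ varies, \eqref{eq:noise} then gives all the positive solutions of~\eqref{eq:RJ}.

We will use a form of~\eqref{eq:Nwave} which contains no product of distributions. Let $A=\diag(a_i)$, $B=\diag(b_i)$, and define $V\in\fm$ by $V_{ij}=-c_{ij}U_{ij}$. Then~\eqref{eq:Nwave} reads $\partial_tU-\partial_xV+[U,V]=0$. For smooth $U$ this is equivalent to the existence of a \emph{frame}, that is, a map $g\colon\R^2\to\mathrm U(N)$ with
\[
\partial_xg=Ug,\qquad\partial_tg=Vg,\qquad g(0,0)=I.
\]
The relation between $U$ and $V$ says that $[A,V]+[B,U]=0$, which is the conservation law
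\begin{equation}\label{eq:cl}
\partial_tH+\partial_xK=0,\qquad H=g^*Ag,\quad K=g^*Bg.
\end{equation}
Thus smooth solutions of~\eqref{eq:Nwave} correspond exactly to smooth maps $g$ with $g(0,0)=I$ such that $\dd g\,g^*$ has zero diagonal and~\eqref{eq:cl} holds. Both conditions remain meaningful when $g$ is Brownian.

To make this precise, put $y(t,x)=xa-tb\in\R^N$ and fix $c_*>\max|c_{ij}|$. A \emph{spacelike path} is a map $\gamma(x)=(h(x),x)$, $x\in[x_0,x_1]$, with $h$ continuous, piecewise affine and $|h'|\le1/c_*$. For $i<j$ the function $y_{ij}=y_i-y_j$ increases strictly along $\gamma$. A \emph{Brownian motion along $\gamma$} is an $\fm$-valued process $W$ whose entries $W_{ij}$, $i<j$, are independent complex Brownian motions, run with the clocks
\[
\E|W_{ij}(x)|^2=\frac{y_{ij}(\gamma(x))-y_{ij}(\gamma(x_0))}{\beta_{ij}}.
\]
Its \emph{development} is the solution of the Stratonovich equation $\dd G=\circ\dd W\,G$, $G(x_0)=I$. The processes $W$ and $G$ determine each other.

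\begin{definition}\label{def:solution}
A \emph{Brownian solution} is a measurable random field $g\colon\R^2\to\mathrm U(N)$ with $g(0,0)=I$ such that
\begin{enumerate}[(a)]
\item for every spacelike path $\gamma$, the process $g(\gamma(\cdot))g(\gamma(x_0))^*$ has the finite-dimensional distributions of the development of a Brownian motion along $\gamma$;
\item almost surely, \eqref{eq:cl} holds in the sense of distributions on $\R^2$.
\end{enumerate}
Its \emph{amplitude} at time $t$ is $U(t)=\partial_xW_t$, where $W_t$ is the Brownian motion whose development is $g(t,\cdot)g(t,0)^*$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\xi$ be a white noise as in~\eqref{eq:noise}.
\begin{enumerate}[(i)]
\item There exists a Brownian solution $g$ with $U(0)=\xi$, and it is a measurable function of $\xi$. Two Brownian solutions with the same initial amplitude are modifications of each other.
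\item The maps $S_t\colon\xi\mapsto U(t)$ preserve the law of white noise, and $S_t\circ S_s=S_{t+s}$ almost surely for all $s,t\in\R$.
\item Let $\rho\in C_c^\infty(\R,\R)$ have integral one. Let $U^\delta$ be the classical solution of~\eqref{eq:Nwave} with data $\delta^{-1}\rho(\cdot/\delta)*\xi$, let $g^\delta$ be its frame, and put $H^\delta=(g^\delta)^*Ag^\delta$. As $\delta\to0$, $H^\delta$ converges in probability in $C(\R,L^1_{\mathrm{loc}})$ to a limit $H$, and $H(t)=g(t,\cdot)^*Ag(t,\cdot)$ almost surely for every $t$.
\item For any $t_1,\dots,t_k$, the amplitudes at these times of the Dirac comb solutions of Section~\ref{sec:comb} converge jointly in law to $(U(t_1),\dots,U(t_k))$ as the mesh tends to zero.
\end{enumerate}
\end{theorem}

Stationarity is part of Definition~\ref{def:solution}, and it is (iii) which shows that we have not selected it by hand. The mollified problems know nothing about Brownian solutions, and yet their limit is at every time a Brownian motion on the flag manifold
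\[
\CO=\{g^*Ag:g\in\mathrm U(N)\}.
\]
This path determines $U(t)$ up to the constant phase rotations $U_{ij}\mapsto e^{\mathrm i(\alpha_i-\alpha_j)}U_{ij}$, which are symmetries of the equation; see Remark~\ref{rem:phases}.

The result has two limitations. The convergence in (iii) is that of $H^\delta$: we prove convergence of the amplitudes themselves for the approximations in (iv), but not for mollified data. Also, we rely on integrability and on the compactness of $\mathrm U(N)$. For~\eqref{eq:3wave} this means that $c_3$ is the middle speed, so the regime of stimulated backscatter is not covered.

\paragraph{Relevant literature.}
The Lax pair of~\eqref{eq:Nwave} is due to Zakharov and Manakov~\cite{ZM}. For the inverse scattering theory, which concerns decaying functions, see~\cite{KRB,BC}, and for the classical Cauchy problem see~\cite{Rauch}. We are not aware of any earlier construction of the dynamics for white noise data, even locally in time. The link between the $N$-wave equations and conservation laws such as~\eqref{eq:cl} was developed by Ferapontov~\cite{Fer}; see also~\cite{MF}.

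The general question whether a Hamiltonian PDE which conserves the $L^2$ norm preserves white noise is discussed in~\cite{OQV}. The closest earlier results are the following.
\begin{itemize}
\item[--] For KdV, invariance was proved on the circle by Quastel and Valk\'o~\cite{QV} and by Oh~\cite{Oh}, and on the line by Killip, Murphy and Visan~\cite{KMV}, who also describe their solutions through the Lax operator. Oh, Tzvetkov and Wang~\cite{OTW} treated a fourth order Schr\"odinger equation. In these models dispersion weakens the interactions between comparable high frequencies.
\item[--] Wave maps in dimension $1+1$ with Brownian data were studied in~\cite{BLS,BJ,Bri}. Brze\'zniak and Jendrej~\cite{BJ} obtain their field as a limit of stationary lattice fields, as we do in Section~\ref{sec:existence}. Wave maps have only two characteristic directions, so the resonant triads of~\eqref{eq:3wave} do not occur.
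\end{itemize}

\paragraph{Sources of the method.}
Treating the solution as a function of the iterated integrals of the noise is the point of view of rough path theory~\cite{Lyons}. Lemma~\ref{lem:unique} belongs to the theory of factorization of monodromy matrices~\cite{Pot,dB,Mal}; we prove the version that we need. The exchange of Euler angles is a known solution of the functional tetrahedron equation~\cite{KKS}. Lemma~\ref{lem:euler} is an identity of Gindikin--Karpelevich type~\cite{GK}, and we use it in the way the Burke property is used for stationary polymers~\cite{Sep}.

\paragraph{Plan of the paper.}
Section~\ref{sec:det} is deterministic and shows that $H$ depends continuously on its initial value. In Section~\ref{sec:comb} we build exact stationary solutions whose amplitudes are Dirac combs. Section~\ref{sec:white} combines the two to prove Theorem~\ref{thm:main}. Appendix~\ref{sec:classical} recalls why classical solutions are global.

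\paragraph{Notation and conventions.}
For $p=(t,x)$ and $q=(t',x')$ we write $p\preceq q$ if $x'-x\ge c_*|t'-t|$. The entries of $v=y(q)-y(p)$ are then nonincreasing, and we put $\sigma_m(v)=v_1+\dots+v_m$. For a Hermitian matrix, $\sigma_m$ denotes the sum of the $m$ largest eigenvalues, which is a convex function. We write $\|M\|$ for the operator norm and $\wedge^mM$ for the $m$-th exterior power, so that $\|\wedge^mM\|$ is the product of the $m$ largest singular values and bounds every minor of order $m$. The matrix units are $E_{ij}$. Constants $C$, and those implied by $\lesssim$, may depend on $a,b,\beta,c_*$.

\section{The conservation law on the flag manifold}\label{sec:det}

Let $f$ be a real polynomial with $f(a_i)=b_i$, so that $K=f(H)$ in~\eqref{eq:cl}. A \emph{weak solution} is a measurable map $H\colon\R^2\to\CO$ with $\partial_tH+\partial_xf(H)=0$ in the sense of distributions. It has a Hermitian Lipschitz potential $\Phi$, given by
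\[
\dd\Phi=H\,\dd x-f(H)\,\dd t,\qquad\Phi(0,0)=0.
\]
For every $t$ we define the trace $H(t)=\partial_x\Phi(t,\cdot)$. It is the weak-$*$ limit of the averages of $H$ over shrinking time intervals around $t$, so it takes values in the convex hull of $\CO$.

\subsection{Transport matrices}

For $v\in\R^N$ with nonincreasing entries, let $\CM(v)$ be the set of entire functions $M\colon\C\to\C^{N\times N}$ such that $M(0)=I$, $M(-\bar z)^*M(z)=I$, $\det M(z)=e^{z\sigma_N(v)}$, and
\[
\|\wedge^mM(z)\|\le e^{\sigma_m(v)\Re z}\qquad\text{for }\Re z\ge0,\quad1\le m\le N.
\]
These conditions are closed under locally uniform limits. We call $M\in\CM(v)$ \emph{full} if
\[
\lim_{r\to+\infty}r^{-1}\log\|\wedge^mM(r)\|=\sigma_m(v),\qquad1\le m\le N.
\]
By submultiplicativity $\CM(w)\CM(v)\subset\CM(v+w)$, and the factors of a full product are full.

The \emph{transport matrix} of a bounded Hermitian function $L$ on $[s_0,s_1]$ is the value $M(z)$ at $s_1$ of the solution of $\partial_sM=zLM$ which equals $I$ at $s_0$. The operator induced by $L$ on $\wedge^m\C^N$ is Hermitian with largest eigenvalue $\sigma_m(L)$. Hence
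\begin{equation}\label{eq:upper}
\|\wedge^mM(z)\|\le\exp\Big(\Re z\int_{s_0}^{s_1}\sigma_m(L(s))\,\dd s\Big),\qquad\Re z\ge0,
\end{equation}
and $M\in\CM(v)$, where $v$ is the integral of the ordered eigenvalues of $L$.

\begin{lemma}\label{lem:transport}
For every weak solution there is an invertible matrix $\Psi(p,z)$, entire in $z$ and locally Lipschitz in $p\in\R^2$, with $\Psi(0,z)=I$, $\partial_z\Psi(p,0)=\Phi(p)$, and
\begin{equation}\label{eq:expansion}
\Psi(q,z)-\Psi(p,z)=z(\Phi(q)-\Phi(p))\Psi(p,z)+O(|q-p|^2).
\end{equation}
On compact sets, all these bounds are independent of the solution. Moreover,
\begin{equation}\label{eq:class}
\Psi_{p,q}:=\Psi(q,\cdot)\Psi(p,\cdot)^{-1}\in\CM(y(q)-y(p))\qquad\text{whenever }p\preceq q.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Psi_0=I$ and $\Psi_1=\Phi$. Suppose that $\Psi_n$ is locally Lipschitz with $\dd\Psi_n=\dd\Phi\,\Psi_{n-1}$. Since $H$ commutes with $f(H)$, we have $\dd\Phi\wedge\dd\Phi=0$, and so
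\[
\dd(\dd\Phi\,\Psi_n)=-\dd\Phi\wedge\dd\Phi\,\Psi_{n-1}=0
\]
in the sense of distributions. Let $\Psi_{n+1}$ be the primitive of $\dd\Phi\,\Psi_n$ which vanishes at the origin. By induction $\|\Psi_n(p)\|\le(C|p|)^n/n!$. Thus $\Psi=\sum_nz^n\Psi_n$ converges and solves $\dd\Psi=z\,\dd\Phi\,\Psi$.

The gradient of $q\mapsto\Psi(q)-z\Phi(q)\Psi(p)$ is $O(|q-p|)$, which gives~\eqref{eq:expansion}. By~\eqref{eq:expansion}, $\Psi$ solves the linear equation along \emph{every} line. So $\Psi$ is invertible, and $\Psi_{p,q}$ is the transport matrix of $s\mapsto\partial_s\Phi(p+s(q-p))$ on $[0,1]$. For fixed $q-p$ and almost every $p$, this derivative has the eigenvalues $y(q)-y(p)$ for almost every $s$. This gives~\eqref{eq:class} for almost every $p$, and then for all $p$ by continuity.
\end{proof}

\begin{lemma}\label{lem:full}
The transport matrix of a continuous function $H_0\colon[0,\ell]\to\CO$ is a full element of $\CM(\ell a)$.
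\end{lemma}

\begin{proof}
For $m=N$ there is nothing to prove, so let $m<N$. Let $L(x)$ be the operator induced by $H_0(x)$ on $\wedge^m\C^N$, minus $\sigma_m(a)$. Its kernel is a line which depends continuously on $x$, and its other eigenvalues are at most $-\kappa$, where $\kappa=a_m-a_{m+1}$. Given $0<\eta<\kappa/2$, we can therefore find a $C^1$ field of unit vectors $e(x)$ with
\[
|Le|\le\eta,\qquad\langle Lw,w\rangle\le-\tfrac\kappa2|w|^2\quad\text{for }w\perp e.
\]
Solve $\psi'=rL\psi$ with $\psi(0)=e(0)$, and write $\psi=\alpha e+w$ with $w\perp e$. The function $F=|\alpha|^2-|w|^2=2|\langle\psi,e\rangle|^2-|\psi|^2$ satisfies
\[
F'=2r\big(|\alpha|^2\langle Le,e\rangle-\langle Lw,w\rangle\big)+O(|e'||\psi|^2)
\ge r\big(\kappa|w|^2-2\eta|\alpha|^2\big)-C_\eta|\psi|^2.
\]
For large $r$ this is positive wherever $F=0$. As $F(0)=1$, we get $|w|\le|\alpha|$ on $[0,\ell]$. It follows that $|\alpha'|\le(r\eta+C_\eta)|\psi|\le2(r\eta+C_\eta)|\alpha|$, so that $|\psi(\ell)|\ge e^{-2(r\eta+C_\eta)\ell}$. Since $\eta$ is arbitrary, this lower bound matches~\eqref{eq:upper}.
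\end{proof}

\subsection{Uniqueness of factorizations}

Let $p_-\preceq p\preceq p_+$, with $p_\pm$ on the line $t=0$. In the identity $\Psi_{p_-,p_+}=\Psi_{p,p_+}\Psi_{p_-,p}$ the left hand side is known from the initial data, while of the two factors we know only~\eqref{eq:class}. The next lemma says that this is enough to identify them.

\begin{lemma}\label{lem:unique}
Let $X,X'\in\CM(v)$ and $Y,Y'\in\CM(w)$. If $YX=Y'X'$ and this product is full in $\CM(v+w)$, then $X=X'$.
\end{lemma}

\begin{proof}
We first evaluate all matrices at a fixed $z=r>0$. Put $\lambda_m=e^{r\sigma_m(v)}$ and $\mu_m=e^{r\sigma_m(w)}$, with $\lambda_0=\mu_0=1$. Write a singular value decomposition $YX=O_1\Sigma O_2^*$, where $\Sigma=\diag(d_1,\dots,d_N)$ and $d_1\ge\dots\ge d_N$. Fullness gives $\vartheta=\vartheta(r)\ge1$ with $\log\vartheta(r)=o(r)$ and
\begin{equation}\label{eq:theta}
\vartheta^{-1}\lambda_m\mu_m\le d_1\cdots d_m\le\lambda_m\mu_m,\qquad1\le m\le N.
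\end{equation}
Factor $XO_2=QR$, with $Q$ unitary and $R$ upper triangular with positive diagonal. The matrix $T=\Sigma R^{-1}=O_1^*YQ$ is upper triangular and has the singular values of $Y$. From $R_{11}\cdots R_{mm}\le\lambda_m$ and~\eqref{eq:theta} we obtain $T_{11}\cdots T_{mm}\ge\mu_m/\vartheta$. For $j\ge m$, the minor of $T$ with rows $1,\dots,m$ and columns $1,\dots,m-1,j$ equals $T_{11}\cdots T_{m-1,m-1}T_{mj}$ and has modulus at most $\mu_m$. Together with~\eqref{eq:theta} this gives
\[
|T_{mj}|\le\vartheta\frac{\mu_m}{\mu_{m-1}},\qquad d_m\ge\vartheta^{-1}\frac{\lambda_m\mu_m}{\lambda_{m-1}\mu_{m-1}}.
\]
Let $J=\diag(\lambda_m/\lambda_{m-1})$. All entries of $JR^{-1}=J\Sigma^{-1}T$ are then bounded by $\vartheta^2$. Its determinant is one, so by Cramer's rule $\|RJ^{-1}\|\lesssim\vartheta^{2N-2}$. The same bounds hold for the factor $R'$ in $X'O_2=Q'R'$, and hence
\[
\|X'(r)X(r)^{-1}\|=\|(R'J^{-1})(JR^{-1})\|\lesssim\vartheta(r)^{2N}=e^{o(r)}.
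\]

Now consider the entire function $F=X'X^{-1}$. It is unitary on the imaginary axis. It is of exponential type in the right half-plane, because $\|X^{-1}\|=\|\wedge^{N-1}X\|/|\det X|$. For $\eta>0$, the function $e^{-\eta z}F(z)$ is bounded on the positive real axis. By the Phragm\'en--Lindel\"of principle it is bounded in each of the two quadrants, and hence bounded by one in the half-plane. Letting $\eta\to0$, we find $\|F\|\le1$ for $\Re z\ge0$. Exchanging $X$ and $X'$ gives the same bound for $F^{-1}$. Since $F(-\bar z)^*=F(z)^{-1}$, the function $F$ is bounded on $\C$, and so $F=F(0)=I$.
\end{proof}

\subsection{Continuity with respect to the data}

\begin{proposition}\label{prop:stability}
Let $H_0\colon\R\to\CO$ be continuous, and let $H^n$ be weak solutions with $H^n(0)\to H_0$ in $L^1_{\mathrm{loc}}$. Then $H^n(t)\to H(t)$ in $L^1_{\mathrm{loc}}$, locally uniformly in $t$, where $H\in C(\R,L^1_{\mathrm{loc}})$ is the only weak solution with $H(0)=H_0$.
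\end{proposition}

\begin{proof}
By Lemma~\ref{lem:transport}, the pairs $(\Phi^n,\Psi^n)$ are relatively compact for locally uniform convergence. Any limit $(\Phi,\Psi)$ satisfies~\eqref{eq:expansion}, \eqref{eq:class}, $\Phi=\partial_z\Psi(\cdot,0)$, and $\partial_x\Phi(0,\cdot)=H_0$. In particular, $H_0$ determines $\Psi$ on the line $t=0$.

Given $p$, choose $p_\pm$ on this line with $p_-\preceq p\preceq p_+$. The product $\Psi_{p,p_+}\Psi_{p_-,p}$ is a transport matrix of $H_0$, and it is full by Lemma~\ref{lem:full}. By Lemma~\ref{lem:unique}, all limits have the same factor $\Psi_{p_-,p}$. So the whole sequence converges, and its limit depends only on $H_0$. Applied to constant sequences, this proves uniqueness.

Put $H(t)=\partial_x\Phi(t,\cdot)$. This function takes values in the convex hull of $\CO$, where $\sigma_m\le\sigma_m(a)$. Let $p=(t,x)$ and $q=(t,x')$ with $x<x'$. Then $\Psi_{p,q}$ is a factor of $\Psi_{p_-,p_+}$ for suitable $p_\pm$, so it is full. By~\eqref{eq:expansion} it is also the transport matrix of $H(t)$ on $[x,x']$, and~\eqref{eq:upper} yields
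\[
(x'-x)\sigma_m(a)\le\int_x^{x'}\sigma_m(H(t,s))\,\dd s,\qquad1\le m\le N.
\]
Hence, for every $t$, we have $H(t,x)\in\CO$ for almost every $x$.

If $t_n\to t$, then $H^n(t_n)$ and $H(t_n)$ converge weak-$*$ to $H(t)$. Their Hilbert--Schmidt norms are pointwise at most $|a|$, and that of $H(t)$ equals $|a|$. So they converge strongly in $L^2_{\mathrm{loc}}$. This gives the continuity of $H$ and the asserted convergence, which allows us to pass to the limit in the equation.
\end{proof}

\section{Stationary Dirac combs}\label{sec:comb}

Proposition~\ref{prop:stability} tells us nothing about the law of $H(t)$, but it allows us to compute this law with any approximation by weak solutions. We will use solutions whose frames are piecewise constant.

\subsection{Euler angles}

For $i<j$ and $\zeta$ in the open unit disc $\mathbb D$, define the rotation
\begin{equation}\label{eq:givens}
R_{ij}(\zeta)=I+Z_{ij}(\zeta)+\big(\sqrt{1-|\zeta|^2}-1\big)(E_{ii}+E_{jj}),\qquad Z_{ij}(\zeta)=\zeta E_{ij}-\bar\zeta E_{ji}.
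\end{equation}
Note that $R_{ij}(\zeta)^*=R_{ij}(-\zeta)$. For $s>0$, let $\nu_s$ be the probability measure on $\mathbb D$ with density $\frac s\pi(1-|\zeta|^2)^{s-1}$. Under $\nu_s$,
\begin{equation}\label{eq:moments}
\E|\zeta|^2=\frac1{s+1},\qquad\E|\zeta|^4=\frac2{(s+1)(s+2)}.
\end{equation}

\begin{lemma}\label{lem:euler}
Each of the two products
\[
R_{23}(\zeta_{23})R_{13}(\zeta_{13})R_{12}(\zeta_{12}),\qquad R_{12}(\zeta_{12})R_{13}(\zeta_{13})R_{23}(\zeta_{23})
\]
defines a bijection from $\mathbb D^3$ onto $\mathcal S=\{G\in\mathrm{SU}(3):G_{11}>0,\ G_{33}>0\}$. If $(\zeta_{12},\zeta_{13},\zeta_{23})$ has law $\nu_s\otimes\nu_{s+s'}\otimes\nu_{s'}$, then the two products have the same law.
\end{lemma}

\begin{proof}
Let $G$ be the first product and put $k_{ij}=\sqrt{1-|\zeta_{ij}|^2}$. Its first row is
\begin{equation}\label{eq:row}
(k_{13}k_{12},\ k_{13}\zeta_{12},\ \zeta_{13}),
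\end{equation}
and $G_{33}=k_{13}k_{23}$, so $G\in\mathcal S$. Conversely, the first row of $G\in\mathcal S$ has the form~\eqref{eq:row} for exactly one pair $(\zeta_{12},\zeta_{13})$. Then $G=\diag(1,Q)R_{13}R_{12}$ with $Q\in\mathrm{SU}(2)$ and $Q_{22}=G_{33}/k_{13}>0$, so that $\diag(1,Q)=R_{23}(\zeta_{23})$ for exactly one $\zeta_{23}$. Taking adjoints shows that the second product is also a bijection. Since each $\nu_s$ is even, it remains to show that $G$ and $G^*$ have the same law.

Suppose first that $s=s'=1$. Let $\Gamma$ be Haar distributed on $\mathrm{SU}(3)$. Almost surely there is a unique decomposition $\Gamma=\Theta G$ with $\Theta\in\mathrm{SU}(3)$ diagonal and $G\in\mathcal S$. The first row of $\Gamma$ is uniform on the unit sphere of $\C^3$, so the parameters $(\zeta_{12},\zeta_{13})$ of $G$ have law $\nu_1\otimes\nu_2$. Conditionally on this row, the law of $\Gamma$ is invariant under left multiplication by $\diag(1,\mathrm{SU}(2))$. The last row of $\Gamma(R_{13}R_{12})^{-1}$, which is $\Theta_{33}(0,-\bar\zeta_{23},k_{23})$, is therefore conditionally uniform on the unit sphere of $\{0\}\times\C^2$. Thus the parameters of $G$ have law $\nu_1\otimes\nu_2\otimes\nu_1$.

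By the invariance of Haar measure, $\Theta$ is independent of $G$, and the law of $G$ is invariant under conjugation by diagonal unitaries. Hence $G^*$ has the law of $\Theta G^*\Theta^*$. The latter is the $\mathcal S$-component of $\Gamma^*=\Theta^*(\Theta G^*\Theta^*)$, and so it has the law of $G$.

For general $s,s'$, the density with respect to the previous case is proportional to
\[
k_{12}^{2s-2}\,k_{13}^{2s+2s'-4}\,k_{23}^{2s'-2}=G_{11}^{2s-2}\,G_{33}^{2s'-2},
\]
which does not change when $G$ is replaced by $G^*$.
\end{proof}

Rewriting one product as the other thus defines a bijection of $\mathbb D^3$ which preserves $\nu_s\otimes\nu_{s+s'}\otimes\nu_{s'}$. The additivity of the parameter is the discrete form of~\eqref{eq:RJ}.

\subsection{Construction of the combs}

Fix a mesh $\varepsilon>0$ and a vector $\theta\in\R^N$. For $i<j$, the \emph{lines of type $ij$} are the components of
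\[
\{p\in\R^2:y_{ij}(p)-\theta_{ij}\in\varepsilon\Z\}.
\]
They are characteristics of speed $c_{ij}$. At a given point $p$, the condition $y_{ij}(p)-\theta_{ij}\in\varepsilon\Z$ defines an equivalence relation on $\{1,\dots,N\}$. For almost every $\theta$, at most two linearly independent conditions of this form hold at any point of the plane, at most one holds at any point of the axis $t=0$, and none holds at the origin. Indeed, the exceptional $\theta$ lie in countably many hyperplanes. We fix such a $\theta$. Then no crossing lies on the axis, and crossings are of two kinds:
\begin{itemize}
\item[--] two lines of types $ij$ and $kl$, with four distinct indices;
\item[--] three lines of types $ij$, $ik$, $jk$, with $i<j<k$. The line of type $ik$ is the middle one, since $c_{ik}$ is a convex combination of $c_{ij}$ and $c_{jk}$.
\end{itemize}

The crossings cut the lines into edges, and we give each edge a label in $\mathbb D$. The edges which meet the axis receive independent labels, with law $\nu_{\beta_{ij}/\varepsilon}$ for type $ij$. We then move away from the axis in both directions of time. At a double crossing each line keeps its label. At a triple crossing the order of the three lines is reversed, and we use Lemma~\ref{lem:euler} to choose the new labels so that the ordered product of the three rotations is unchanged. Since the speeds are bounded, each label is determined after finitely many steps.

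Define $g^\varepsilon$ to be constant between the lines, equal to $I$ at the origin, and to be multiplied on the left by $R_{ij}(\zeta)$ whenever an edge of type $ij$ with label $\zeta$ is crossed in the direction of increasing $x$. This rule is consistent around triple crossings by construction, and around double crossings because the two rotations commute. So $g^\varepsilon$ is well defined. On the lines we make it right-continuous in $x$. Its \emph{amplitude} $U^\varepsilon(t)$ is the measure on $\R$ with an atom $Z_{ij}(\zeta)$ at the position of each edge at time $t$.

If a spacelike path $\gamma$ passes through a crossing or ends on a line, we agree that it meets the same edges as $\gamma+(\eta^2,\eta)$ does for all small $\eta>0$. This is consistent with the right-continuity of $g^\varepsilon$.

\begin{proposition}\label{prop:comb}
The function $(g^\varepsilon)^*Ag^\varepsilon$ is a weak solution. The labels of the edges met by any spacelike path are independent, and those of type $ij$ have law $\nu_{\beta_{ij}/\varepsilon}$.
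\end{proposition}

\begin{proof}
The form $H\dd x-K\dd t$ takes the value $(g^\varepsilon)^*\diag(y(\tau))g^\varepsilon$ on a vector $\tau$. If $\tau$ is tangent to a line of type $ij$, then $y_i(\tau)=y_j(\tau)$, so $\diag(y(\tau))$ commutes with $R_{ij}(\zeta)$. The tangential component of this piecewise constant form is therefore continuous across every edge, and the form is closed.

For the second claim we may assume that the path, which is the graph of $h$, avoids the crossings. Extend $h$ to a compactly supported function on $\R$ with $|h'|\le1/c_*$, still avoiding them. For $0\le s\le1$, the graph of $sh$ meets each line exactly once, and for $s=0$ the claim holds by definition. As $s$ increases, the graph passes over finitely many crossings, always moving away from the axis. At a double crossing the labels are kept. At a triple crossing three labels are transformed by the bijection of Lemma~\ref{lem:euler} or its inverse. This preserves their joint law, because $\beta_{ik}=\beta_{ij}+\beta_{jk}$, and it preserves their independence from the other labels. Crossings passed simultaneously involve disjoint sets of edges.
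\end{proof}

\subsection{The limit along a spacelike path}

Let $W$ be a Brownian motion along $\gamma$, and let $D(x)$ be the diagonal matrix with entries $D_i(x)=\sum_{j\ne i}\E|W_{ij}(x)|^2$. In It\^o form, the development of $W$ solves
\begin{equation}\label{eq:ito}
\dd G=\big(\dd W-\tfrac12\dd D\big)G,\qquad\text{so that}\quad\E G(x)=e^{-D(x)/2}.
\end{equation}
Let $W^\varepsilon(x)$ be the sum of the matrices $Z_{ij}(\zeta)$ over the edges met by $\gamma$ up to $x$, and put $G^\varepsilon(x)=g^\varepsilon(\gamma(x))g^\varepsilon(\gamma(x_0))^*$.

\begin{lemma}\label{lem:donsker}
As $\varepsilon\to0$, $(W^\varepsilon,G^\varepsilon)$ converges in law to $(W,G)$ in the Skorokhod topology. Moreover,
\begin{equation}\label{eq:modulus}
\E\|g^\varepsilon(p)-g^\varepsilon(q)\|^2\lesssim|p-q|+\varepsilon,\qquad p,q\in\R^2.
\end{equation}
\end{lemma}

\begin{proof}
A piece of $\gamma$ on which $y_{ij}$ increases by $\ell$ meets $\ell/\varepsilon+O(1)$ lines of type $ij$. By Proposition~\ref{prop:comb} and~\eqref{eq:moments}, their labels are independent and rotation invariant, with second moment $\varepsilon/\beta_{ij}+O(\varepsilon^2)$ and fourth moment $O(\varepsilon^2)$. The invariance principle for triangular arrays gives $W^\varepsilon\to W$.

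By~\eqref{eq:givens} we have $\dd G^\varepsilon=(\dd W^\varepsilon-\frac12\dd D^\varepsilon)G^\varepsilon_-$, where $D^\varepsilon$ is the sum of the matrices $2(1-\sqrt{1-|\zeta|^2})(E_{ii}+E_{jj})$. This process is nondecreasing, with mean $D+O(\varepsilon)$ and variance $O(\varepsilon)$, so it converges uniformly in probability to $D$. The martingale $W^\varepsilon$ has bounded expected quadratic variation, and $D^\varepsilon$ has bounded expected variation. Under these two conditions, convergence in law of the drivers of a linear stochastic equation implies joint convergence of drivers and solutions~\cite[Theorem~5.4]{KP}. The limit equation is~\eqref{eq:ito}.

If $p\preceq q$, then by independence $\E[g^\varepsilon(q)g^\varepsilon(p)^*]$ is a product of $O(1+|p-q|/\varepsilon)$ diagonal matrices with entries in $[1-C\varepsilon,1]\cap[0,1]$. Since $\|G-I\|^2\le2\Re\operatorname{tr}(I-G)$ for unitary $G$, we get~\eqref{eq:modulus}. For general $p,q$, compare both with a point $o\preceq p,q$ at distance $O(|p-q|)$.
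\end{proof}

\section{The equation with white noise data}\label{sec:white}

\subsection{Existence}\label{sec:existence}

Take any sequence of meshes tending to zero. Since $\mathrm U(N)$ is compact, $(g^\varepsilon(p))_{p\in\Q^2}$ converges in law along a subsequence. By~\eqref{eq:modulus} the limit satisfies
\begin{equation}\label{eq:continuity}
\E\|g(p)-g(q)\|^2\lesssim|p-q|.
\end{equation}
It therefore extends to a measurable random field on $\R^2$ which satisfies~\eqref{eq:continuity}, and by~\eqref{eq:modulus} all finite-dimensional distributions of $g^\varepsilon$ converge to those of $g$. Property (a) of Definition~\ref{def:solution} now follows from Lemma~\ref{lem:donsker}.

For a test function $\varphi$, Proposition~\ref{prop:comb} gives
\[
\int_{\R^2}(g^\varepsilon)^*(A\,\partial_t\varphi+B\,\partial_x\varphi)g^\varepsilon\,\dd t\,\dd x=0.
\]
By~\eqref{eq:modulus}, the Riemann sum of this integral on a grid of size $\eta\le1$ is $O_\varphi(\sqrt{\eta+\varepsilon})$ in $L^2(\mathbb P)$. We let $\varepsilon\to0$, and then $\eta\to0$ using~\eqref{eq:continuity}. The same integral for $g$ thus vanishes almost surely. A countable dense set of test functions gives (b), and we have proved the following.

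\begin{proposition}\label{prop:existence}
Every sequence of meshes tending to zero has a subsequence along which $g^\varepsilon$ converges, in finite-dimensional distributions, to a Brownian solution.
\end{proposition}

\subsection{Uniqueness}

Proposition~\ref{prop:stability} identifies $g^*Ag$, which determines $g$ only up to a diagonal unitary factor at each point. The next lemma recovers this factor. It is a statement about laws, so it can be applied to two solutions which are not adapted to a common filtration.

\begin{lemma}\label{lem:phase}
Let $G$ be the development of a Brownian motion along $\gamma$, and let $x_0=s_0<\dots<s_n=x_1$ be the uniform partition. For each $i$,
\[
\lim_{n\to\infty}\prod_{l=1}^n\big(G(s_l)G(s_{l-1})^*\big)_{ii}=e^{-D_i(x_1)/2}\qquad\text{in }L^2(\mathbb P).
\]
\end{lemma}

\begin{proof}
The factors $\chi_l$ are independent and bounded by one in modulus, and by~\eqref{eq:ito} their product has the stated mean. With $\tilde G=G\,G(s_{l-1})^*$ we have
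\[
\chi_l-1=\sum_{j\ne i}\int_{s_{l-1}}^{s_l}\tilde G_{ji}\,\dd W_{ij}-\frac12\int_{s_{l-1}}^{s_l}\tilde G_{ii}\,\dd D_i.
\]
On this interval $\E|\tilde G_{ji}|^2=O(1/n)$ for $j\ne i$, so $\chi_l$ has variance $O(n^{-2})$. The variance of the product is at most the sum of these variances, which is $O(1/n)$.
\end{proof}

Let $g$ be any Brownian solution and let $H=g^*Ag$. By (a) and~\eqref{eq:ito}, $g$ satisfies~\eqref{eq:continuity}. The averages of $H$ over shrinking time intervals around $t$ therefore converge to $g(t,\cdot)^*Ag(t,\cdot)$ in $L^2(\mathbb P;L^2_{\mathrm{loc}})$. So the trace of Section~\ref{sec:det} satisfies
\begin{equation}\label{eq:trace}
H(t)=g(t,\cdot)^*Ag(t,\cdot)\qquad\text{almost surely, for every }t.
\end{equation}

\begin{proposition}\label{prop:uniqueness}
If two Brownian solutions $g,g'$ on the same probability space have the same initial amplitude, then $g(p)=g'(p)$ almost surely for every $p$.
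\end{proposition}

\begin{proof}
The two fields agree on the line $t=0$, where they have a continuous version. By~\eqref{eq:trace} and Proposition~\ref{prop:stability}, almost surely $g^*Ag=g'^*Ag'$ almost everywhere. By Fubini's theorem and~\eqref{eq:continuity}, the equality holds almost surely at each fixed point. Hence $\Theta(p)=g'(p)g(p)^*$ commutes with $A$, and so it is diagonal.

Join a point of the line $t=0$ to $p$ by a spacelike segment $\gamma$, and form the products of Lemma~\ref{lem:phase} along $\gamma$ for $g$ and for $g'$. The diagonal factors telescope, and $\Theta=I$ at the starting point. So the product for $g'$ is $\Theta_{ii}(p)$ times the product for $g$. Both converge to the same positive constant, which forces $\Theta_{ii}(p)=1$.
\end{proof}

\begin{remark}\label{rem:phases}
The same computation reconstructs $U(t)$ from $H(t)$. Choose $\tilde g(x)$, as a measurable function of $H(t,x)$, with $\tilde g^*A\tilde g=H(t)$. Then $\tilde g=\Theta g(t,\cdot)$ with $\Theta$ diagonal, and the phase of the product of Lemma~\ref{lem:phase} for $\tilde g$ converges to $\Theta_{ii}(x_1)\overline{\Theta_{ii}(x_0)}$. This determines $g(t,\cdot)$ up to a constant diagonal unitary on the left, and $U(t)$ up to conjugation by it.
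\end{remark}

\subsection{The flow and its approximations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Brownian solutions exist by Proposition~\ref{prop:existence}. By~\eqref{eq:continuity} they are determined by their values on $\Q^2$, and both conditions of Definition~\ref{def:solution} depend only on the law of these values. Given two such laws, possibly equal, realize them on one probability space so that they share their initial amplitude $\xi$ and are conditionally independent given $\xi$. By Proposition~\ref{prop:uniqueness} the two fields coincide. As in the Yamada--Watanabe argument, their conditional laws are then the same Dirac mass. So the law of a Brownian solution is unique, and the solution is a measurable function of $\xi$.

(ii) Property (a) on horizontal lines says that $U(t)$ is a white noise with the intensities~\eqref{eq:noise}. The field $(t,x)\mapsto g(s+t,x)g(s,0)^*$ is again a Brownian solution, because right multiplication of $g$ by a unitary independent of $(t,x)$ leaves the increments in (a) unchanged and conjugates~\eqref{eq:cl}. Its amplitude is $U(s)$ at time $0$ and $U(s+t)$ at time $t$. By (i), $U(s+t)=S_t(U(s))$ almost surely.

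(iii) The classical solution $U^\delta$ is global by Lemma~\ref{lem:classical}, and $H^\delta$ is a weak solution. On the line $t=0$, the frame $g^\delta$ solves a differential equation on a compact group, driven by the mollified noise. The solutions of such an equation converge locally uniformly in probability, with a limit independent of the mollifier~\cite[Section~3]{GIP}, and this limit is the Stratonovich solution~\cite[Chapter~VI, Section~7]{IW}. Hence $H^\delta(0)$ converges locally uniformly in probability to the continuous function $H(0)$. We apply Proposition~\ref{prop:stability} along almost surely convergent subsequences and conclude with~\eqref{eq:trace}.

(iv) By Proposition~\ref{prop:existence} and uniqueness in law, $g^\varepsilon\to g$ in finite-dimensional distributions, with no need for a subsequence. By Lemma~\ref{lem:donsker}, the primitives of $U^\varepsilon(t_1),\dots,U^\varepsilon(t_k)$ are tight. In any joint limit with $g^\varepsilon$, the $l$-th primitive is a Brownian motion with development $g(t_l,\cdot)g(t_l,0)^*$, so it equals $W_{t_l}$.
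\end{proof}

\appendix

\section{Classical solutions}\label{sec:classical}

The following fact is standard; compare~\cite{Rauch} for three waves.

\begin{lemma}\label{lem:classical}
For all data in $C^\infty(\R,\fm)$, equation~\eqref{eq:Nwave} has a unique smooth solution on $\R^2$.
\end{lemma}

\begin{proof}
By finite speed of propagation we may assume that the data have compact support. For $c\ne c'$,
\[
\|u_0(x-ct)v_0(x-c't)\|_{L^2(\R^2)}=|c-c'|^{-1/2}\|u_0\|_{L^2}\|v_0\|_{L^2}.
\]
Put $\|u\|_c=\|u(0)\|_{L^2}+\|(\partial_t+c\partial_x)u\|_{L^1([-T,T],L^2)}$. Duhamel's formula gives
\[
\|uv\|_{L^1([-T,T],L^2)}\lesssim T^{1/2}|c-c'|^{-1/2}\|u\|_c\|v\|_{c'}.
\]
Every product in~\eqref{eq:Nwave} involves two different speeds. So the equation can be solved by contraction, on a time interval which depends only on the $L^2$ norm of the data. The same estimate, applied inductively to the differentiated equations, bounds all Sobolev norms on that interval.

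It remains to control the $L^2$ norm. The quantities $\tau_{ikj}=\Re(U_{ik}U_{kj}U_{ji})$ and $\Delta_{ikj}=a_{ik}b_{kj}-a_{kj}b_{ik}$ are totally antisymmetric in their indices, and $c_{kj}-c_{ik}=\Delta_{ikj}/(a_{ik}a_{kj})$. For each $i$ we get
\[
\sum_{j\ne i}\frac1{a_{ij}}(\partial_t+c_{ij}\partial_x)|U_{ij}|^2=-2\sum_{\substack{j,k\ne i\\j\ne k}}\frac{\Delta_{ikj}\tau_{ikj}}{a_{ij}a_{ik}a_{kj}}=0,
\]
because the summand changes sign when $j$ and $k$ are exchanged. Multiplying by $\beta_i$ and summing over $i$, we see that the positive form $\sum_{i<j}(\beta_{ij}/a_{ij})\|U_{ij}(t)\|^2_{L^2}$ is conserved.
\end{proof}

\end{document}
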